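\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ba}[1]{\left\langle #1 \right\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Givental graphs and the Pfaffian--Grassmannian pair]{Givental graphs and the Pfaffian--Grassmannian correspondence}
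\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Pfaffian and the Grassmannian Calabi--Yau threefolds are not birational, but one Picard--Fuchs equation governs the genus zero Gromov--Witten invariants of both. Hosono and Konishi predicted that the two theories are branches of a single theory in every genus. We prove this: the potentials of one threefold are obtained from those of the other by analytic continuation and a sum over Givental graphs. We deduce it from a general theorem. If two Calabi--Yau threefolds have the same class in the Grothendieck ring of varieties modulo $\LL-1$, then their potentials satisfy the same Givental-invariant algebraic differential equations.
\end{abstract}

\maketitle

\section{Introduction}

A general seven-dimensional space of skew forms on $\C^7$ defines two Calabi--Yau threefolds. The first, $X\subset\Gr(2,7)$, consists of the planes on which all these forms vanish. The second, $Y\subset\PP^6$, consists of the forms of rank four. Both have Picard rank one, their degrees are $42$ and $14$, and they are not birational. R{\o}dland~\cite{Rod} discovered that they correspond to two boundary points of the same mirror family. The resulting predictions in genus zero are theorems~\cite{BCKS,Kim,BCK,Tjo}. The threefolds are also derived equivalent~\cite{BC,Kuz}, and they are two phases of one non-abelian gauged linear sigma model~\cite{HT}.

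In higher genus, the theory of Bershadsky, Cecotti, Ooguri, and Vafa~\cite{BCOV,YY,ABK} attaches to a mirror family one sequence of amplitudes. Their limits at different boundary points are related by sums over Feynman graphs. Hosono and Konishi~\cite{HK} applied this theory to R{\o}dland's family and predicted the invariants of $X$ and $Y$ up to genus five. Their computation assumes that the two Gromov--Witten theories are limits of the same amplitudes. As far as we know, this correspondence has been open in every positive genus.

The nearest known results are of a different kind. Correspondences in all genera have been proved for certain birational pairs, such as threefold flops~\cite{LR} and toric crepant transformations~\cite{CI}. The structure predicted in~\cite{BCOV} has been established for the quintic~\cite{CGL,GJR}. For the quintic and three weighted hypersurfaces, the conifold gap is now known as well~\cite{CGYZ}. These results do not compare two non-birational threefolds.

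Dunin-Barkowski, Shadrin, and Spitz~\cite{DSS} showed that a symmetry which looks unexpected in flat coordinates, Dubrovin's inversion, is the action of a very simple element of the Givental group~\cite{Giv01,Giv04}. They write the action as a sum over graphs, observe that few graphs survive, and resum the remaining leaves by the dilaton equation. We treat the Pfaffian--Grassmannian correspondence in the same way.

The Givental element comes from the identity
\begin{equation}\label{eq:martin}
([X]-[Y])\,\LL^6=0,\qquad \LL=[\mathbb{A}^1],
\end{equation}
in the Grothendieck ring $K_0$ of complex varieties. It is Martin's refinement~\cite{Mar} of a theorem of Borisov~\cite{Bor}. Identities in $K_0$ are generated by blow-ups~\cite{Bit}. In genus zero, Iritani and Koto~\cite{Iri23,IK} decomposed the quantum cohomology of blow-ups and projective bundles, using torus actions and shift operators. Katzarkov, Kontsevich, Pantev, and Yu~\cite{KKPY} turned the summands into additive invariants of varieties, called atoms. We borrow both ideas.

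\subsection{Goals of the paper}

Our main result is the Pfaffian--Grassmannian correspondence in all genera, Theorem~\ref{thm:PG}. In each genus, one and the same rational function of the Yukawa coupling and its derivatives gives the potentials of $X$ and of $Y$. In particular, the potentials converge and continue analytically. After continuation they differ by an element of a six-dimensional subgroup of the Givental group, and this element is determined by genus zero.

Our second result, Theorem~\ref{thm:CY}, holds for arbitrary Picard rank and does not assume that a mirror exists. It says that the Givental-invariant algebraic differential equations for the potentials of a Calabi--Yau threefold depend only on its class in $K_0/(\LL-1)$. It applies to all pairs that are L-equivalent in the sense of~\cite{KS}.

Two further borrowed ideas enter the proofs. The reading of torus localization as a Givental transformation is due to Givental~\cite{Giv01}; see~\cite{CGT,CGL} for non-isolated fixed loci. Realizing a threefold as a fixed component of a space with polynomial invariants is the method of Chang, Guo, and Li~\cite{CGL}, and the space we use for this is a variant of that of Fan and Lee~\cite{FL19}.

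\subsection{Organization of the paper}

Section~\ref{sec:graphs} sets up the sums over graphs and proves a unique factorization property of partition functions. In Section~\ref{sec:torus} we show that the factors define an additive function on $K_0$. In Section~\ref{sec:CY} we find the graphs that survive for Calabi--Yau threefolds and prove the general theorem. Section~\ref{sec:PG} applies it to R{\o}dland's pair.

\section{Givental group action and factorization}\label{sec:graphs}

\subsection{Tame partition functions}

Let $V$ be a finite free $\mathbb{Z}/2$-graded module over a commutative $\C$-algebra, with an even supersymmetric perfect pairing $\eta$. All tensors are even, and we suppress Koszul signs. A \emph{theory} on $V$ is a collection of symmetric $n$-linear forms $\ba{\ }_g$ on $V[[z]]$, for $n\geq1$ and $2g-2+n>0$, with the following properties.
\begin{enumerate}
\item[(T1)] $\ba{x_1z^{k_1},\dots,x_nz^{k_n}}_g=0$ if $\sum k_i>3g-3+n$.
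\item[(T2)] The formula $\eta(x_1\bullet x_2,x_3)=\ba{x_1,x_2,x_3}_0$ defines an associative product with a unit $e$, and for $\sum k_i=n-3$ we have
$$
\ba{x_1z^{k_1},\dots,x_nz^{k_n}}_0=\binom{n-3}{k_1,\dots,k_n}\,\eta(x_1\bullet\dots\bullet x_n,e).
$$
\end{enumerate}
We identify a theory with its partition function
$$
Z(\mathbf t)=\exp\sum_{g,n}\frac{\hbar^{g-1}}{n!}\ba{\mathbf t,\dots,\mathbf t}_g,
$$
considered up to a factor independent of $\mathbf t$. A cohomological field theory (CohFT) with unital Frobenius algebra gives a theory: one replaces $z$ by $\psi$-classes and integrates over $\Mbar_{g,n}$. We do not require the unit to be flat.

\subsection{Sums over graphs}

We use three operations; see~\cite{Giv01,DSS,PPZ}.

An invertible series $P\in\mathrm{Hom}(V',V)[[z]]$ is \emph{symplectic} if $\eta(P(-z)x,P(z)y)=\eta'(x,y)$. The correlators of the theory $P^*Z$ on $V'$ are sums over connected stable graphs, each divided by the order of its automorphism group. Vertices carry the correlators of $Z$, a leaf with argument $x(z)$ carries $P(z)x(z)$, and an edge carries
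\begin{equation}\label{eq:edge}
\frac{\eta^{-1}-(P(z)\otimes P(w))\,\eta'^{-1}}{z+w}.
\end{equation}
The \emph{shift} by $T\in z^2V^{\ev}[[z]]$ is $\Sh_TZ(\mathbf t)=Z(\mathbf t+T)$. The \emph{scaling} $c\cdot Z$ by an invertible scalar $c$ multiplies the correlators by $c^{2-2g-n}$.

Scalings commute with $P^*$, and
\begin{equation}\label{eq:rules}
(PP')^*=P'^*P^*,\quad \Sh_TP^*=P^*\Sh_{PT},\quad c\cdot\Sh_TZ=\Sh_{cT}(c\cdot Z).
\end{equation}
We call $Z$ and $P^*\Sh_T(c\cdot Z)$ \emph{equivalent}. By (T1) all sums involved are finite, so equivalence is preserved by arbitrary homomorphisms of coefficient rings.

Over a complete local ring we also use shifts containing a term $T_1z$, with $T_1$ in the maximal ideal. They preserve CohFTs and obey~\eqref{eq:rules}. They involve infinite sums, so we do \emph{not} count them as equivalences.

\subsection{Factorization}

The product of theories on $V_1$ and $V_2$ is the theory $Z_1(\mathbf t_1)Z_2(\mathbf t_2)$ on $V_1\oplus V_2$. A theory on a non-zero space is \emph{indecomposable} if it is not equivalent to a product with $V_1,V_2\neq0$.

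\begin{proposition}\label{prop:factor}
A theory over an algebraically closed field is equivalent to a product of indecomposable theories. The corresponding decomposition of $(V,\bullet)$ into ideals is unique. The factors are unique up to equivalence, and they remain indecomposable over every larger field.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:factor}]
Existence follows by induction on the dimension. Let $V=V_1\oplus V_2$ be a decomposition into ideals, and let $e_2$ be the unit of $V_2$. We say that $Z$ \emph{splits} along it if $P^*Z$ is a product for some $P=\Id+O(z)$. Shifts, scalings and constant isometries preserve products. Hence every equivalence with a product gives a splitting, with equivalent factors.

For $k\geq1$, $x\in V_1$ and $y\in V_2$ put
$$
\nu_k(x,y)=\langle x,y,\underbrace{e_2,\dots,e_2}_{k+1}\rangle_0 .
$$
Call $Z$ \emph{normalized} if all $\nu_k$ vanish. A product is normalized.

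Apply $P=\Id+rz^k+O(z^{k+1})$ to any theory. By (T1), this does not change $\nu_l$ for $l<k$. The new graphs in $\nu_k$ have either one leaf decorated by $rz^k$ or one edge, and all their vertices are given by (T2). Such a vertex vanishes if it has arguments in both ideals. In a graph with one edge, the vertex carrying $x$ carries another leaf, so it vanishes. The only surviving graph has $rz^k$ on the leaf $x$. Thus
\begin{equation}\label{eq:nu}
\nu_k(x,y)\longmapsto\nu_k(x,y)+\eta(rx,y).
\end{equation}
The block $V_1\to V_2$ of $r$ can be prescribed freely, and it determines the block $V_2\to V_1$. So every theory can be normalized, order by order, over its own field.

Now suppose that $Z$ is a product and $P^*Z$ is normalized, with $P=\Id+O(z)$. Let $P_d$ be the exponential of the block-diagonal part of $\log P$. If $P\neq P_d$, then $P=P_d(\Id+rz^k+\cdots)$ with $r\ne0$ off-diagonal. Since $P_d^*Z$ is a product, this contradicts~\eqref{eq:nu}. So $P$ is block-diagonal.

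It follows that a theory splits if and only if one, and then each, of its normalizations is a product. Hence splitting does not depend on the field, and the two factors are unique up to equivalence.

Finally, let a product of indecomposable theories $Z_i$ on spaces $U_i$ split along $V_1\oplus V_2$. Normalize each $Z_i$ with respect to $(U_i\cap V_1)\oplus(U_i\cap V_2)$. Their product is then normalized, so it is a product along $V_1\oplus V_2$. Thus each $Z_i$ splits, and each $U_i$ lies in $V_1$ or in $V_2$. This gives the uniqueness of the ideals.
\end{proof}

\begin{notation}
Two theories over algebraically closed extensions of $\C$ have the same \emph{type} if they become equivalent after $\C$-embeddings of the two fields into a third one. Field extensions can be amalgamated, so this is an equivalence relation. We denote by $\mathcal T$ the free abelian group on the types of indecomposable theories.
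\end{notation}

\section{Torus actions and the Grothendieck ring}\label{sec:torus}

\subsection{The generic theory of a variety}

Let $W$ be a connected smooth projective variety. Its Novikov ring $\C[[Q]]$ is indexed by the effective curve classes modulo torsion. For a formal point $\tau\in H^{\ev}(W)$, let $\Omega^W_\tau$ be the Gromov--Witten CohFT at $\tau$ and $Z^W_\tau$ its theory, that is, the total ancestor potential. It does not depend on the component of $\tau$ in $H^0$. The component in $H^2$ enters through $Q^\beta e^{\tau\cdot\beta}$.

Let $\tau'$ and $a$ be coordinates on $\bigoplus_{i\geq2}H^{2i}(W)$ and on $H^{\ev}(W)$. The \emph{generic theory} of $W$ is
$$
Z^W_\gen=\Sh_{az}Z^W_{\tau'}\quad\text{over the domain}\quad\mathcal O_W=\C[[Q]][[\tau',a]].
$$
By (T2) its product is $x*y*(\one-a)^{-1}$, where $*$ is the quantum product. So the two products have the same ideals. Let $\mu(W)\in\mathcal T$ be the sum of the types of the indecomposable factors of $Z^W_\gen$ over an algebraic closure of the fraction field of $\mathcal O_W$. We extend $\mu$ additively to disjoint unions.

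\begin{theorem}\label{thm:weights}
Let $\C^*$ act on $W$. For a component $B$ of the fixed locus, let $c_B$ be the sum of the weights on its normal bundle. Then
$$
\sum_Bc_B\,\mu(B)=0 .
$$
\end{theorem}

The proof is given in Section~\ref{sec:seidel}, after two preparatory steps.

\subsection{Localization in terms of graphs}

Let $\lambda$ be the equivariant parameter and $N$ the normal bundle of the fixed locus. We identify $V=H^*_{\C^*}(W)\otimes\C(\lambda)$ with $\bigoplus_BH^*(B)\otimes\C(\lambda)$. From now on, for a variety with a torus action, $\Omega^W_\tau$ and $Z^W_\tau$ are equivariant. We take coordinates of $\tau$ in a homogeneous $\C[\lambda]$-basis of $H^{\ev}_{\C^*}(W)$. The superscript $\tw$ refers to the fixed locus with virtual classes divided by the equivariant Euler class of $R\pi_*f^*N$. In both settings, put
$$
M_\tau(z)x=x+\sum_{\beta,m,i}\frac{Q^\beta}{m!}\Big\langle x,\frac{\phi_i}{z-\psi},\tau,\dots,\tau\Big\rangle_{0,m+2,\beta}\phi^i
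$$
and $S_\tau(z)=M_\tau(-z)^{-1}$. Here the brackets are descendant invariants and $\phi_i,\phi^i$ are dual bases. The coefficients of $M^W_\tau$ are rational in $z$, and we expand them at $z=0$.

\begin{proposition}\label{prop:loc}
Over $\C(\lambda)[[Q,\tau]]$ there are an even vector $\sigma$ and a symplectic series $P$, with $\sigma\equiv\tau$ and $P\equiv\Id$ modulo $Q$, such that
\begin{align}
Z^W_\tau&=P^*\,\Sh_{z(\one-P\one)}\,Z^\tw_\sigma,\label{eq:loc}\\
M^W_\tau(z)&=M^\tw_\sigma(z)\,P(-z).\label{eq:birkhoff}
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
We follow~\cite{Giv01,CGT,CGL}. In a fixed stable map, call a maximal connected subcurve that maps to the fixed locus a \emph{vertex}. The other components cover orbit closures and have at most two special points each, so they form \emph{chains}. The torus acts non-trivially on the smoothing of a node between a vertex and a chain. Hence the fixed loci are, up to automorphisms, fibre products of moduli of vertices and moduli of chains.

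In the virtual localization formula (\cite{GP}; see~\cite{FL16} for non-isolated orbits), a vertex contributes its twisted virtual class. A node as above contributes $\eta^{-1}/(-\psi-\psi')$, where the equivariant class $\psi'$ on the side of the chain is invertible. We will not need the contributions of the chains explicitly.

Forget the map and the markings that carry $\tau$, and stabilize. All chains and some vertices of genus zero are contracted. Sum the contributions of the contracted trees. Trees attached to one surviving vertex, together with the markings $\tau$ on that vertex, give a vector $\epsilon(\psi)$. Trees leading to one of the $n$ markings, including the empty tree, give an operator $L(\psi)$. Trees joining two surviving vertices give a bivector. All three are power series in the descendant classes of the surviving vertices. Modulo $Q$ we have $\epsilon\equiv\tau$ and $L\equiv\Id$.

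Write $[\ ]_+$ for the part with non-negative powers of $z$, and $S=S^\tw_\sigma$. By iteration there is a unique $\sigma$ such that $T=[S(\epsilon-\sigma)]_+$ has no constant term. The comparison of descendants and ancestors~\cite{KM} says that, at the point $\sigma$, a descendant insertion $x(\psi)$ gives the same class on the moduli of curves as the ancestor insertion $[Sx]_+$. Apply it to all half-edges and to the insertions $\epsilon-\sigma$. Then $\Omega^W_\tau$ becomes a sum over stable graphs. Its vertices carry the CohFT $\Sh_T\Omega^\tw_\sigma$, its leaves carry $P=[SL]_+$, and its edges carry some bivector $E(z,w)$.

Restrict this sum to a separating boundary divisor, as in~\cite[Section~2]{PPZ}. The two sides are contracted with $\eta^{-1}-(z+w)E$. The splitting axiom for $W$ then shows that $\Omega^W_\tau\otimes\Omega^W_\tau$ annihilates
$$
(P(z)^{-1}\otimes P(w)^{-1})\big(\eta^{-1}-(z+w)E\big)-\eta^{-1}.
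$$
Take genus zero on both sides, with one arbitrary insertion and many units on each. The monomials $\psi^i\otimes\psi^j$ of a given degree are then independent, so the lowest homogeneous part of this series vanishes. Hence the series is zero. So $P$ is symplectic and $E$ is given by~\eqref{eq:edge}.

It remains to localize $-zM^W_\tau(-z)\one$ and $M^W_\tau(-z)x$. The terms in which the descendant marking lies on a vertex give the negative powers of $z$. The other terms give $-z\one+\epsilon(z)$ and $L(z)x$ respectively. So the first vector is a point of the Lagrangian cone of the twisted theory, and the second is tangent to the cone at that point.

The operator $S$ maps this cone to the ancestor cone. The latter contains the germ of $zV[[z]]$ at $-z\one$ and has tangent space $V[[z]]$ along it~\cite{CG,Giv04}. Since $[S(-z\one+\epsilon)]_+=-z\one+T$, our point is mapped to $-z\one+T$. Consequently $SM^W_\tau(-z)x=[SLx]_+=Px$. This is~\eqref{eq:birkhoff}, and for $x=\one$ it gives $T=z(\one-P\one)$.
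\end{proof}

\subsection{Removing the twist}

Fix an ample class on $W$ and specialize $Q^\beta$ to $q^{\deg\beta}$. Let $\Bbbk$ be an algebraic closure of $\C((\lambda^{-1}))$.

\begin{proposition}\label{prop:untwist}
Let $\sigma,b$ be two sets of coordinates on $H^{\ev}(B)$. There is an injective homomorphism $\iota\colon\mathcal O_B\to\Bbbk[[q,\sigma,b]]$ such that $\Sh_{bz}Z^{B,\tw}_\sigma$ is equivalent to $\iota(Z^B_\gen)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:untwist}]
Let $N_l$ be the part of $N|_B$ of weight $l$. The twisting class is the product over $l$ of
\begin{equation}\label{eq:twist}
(l\lambda)^{(g-1)\operatorname{rk}N_l-c_1(N_l)\cdot\beta}\exp\sum_{k\geq1}\frac{(-1)^k(k-1)!}{(l\lambda)^k}\operatorname{ch}_k(R\pi_*f^*N_l).
\end{equation}
The prefactors amount to a scaling, a constant isometry, and a substitution $Q^\beta\mapsto\kappa_\beta Q^\beta$ with $\kappa_\beta\in\C^*\lambda^{\mathbb Z}$.

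The twist by the exponentials is defined over $\C[[\lambda^{-1}]][[Q]]$. Quantum Riemann--Roch~\cite{CG} says that it acts on the descendant potential as the quantization of a symplectic operator $\Delta\equiv\Id$ modulo $\lambda^{-1}$, and on the Lagrangian cone as $\Delta$ itself. So there is $\tau(\sigma)$ for which $\Delta$ maps the tangent space $S_\tau^{-1}V[[z]]$ to the corresponding twisted tangent space at $\sigma$. Then $R=S_\tau\Delta^{-1}(S^\tw_\sigma)^{-1}$ is a power series in $z$. Modulo $\lambda^{-1}$ we have $\tau\equiv\sigma$ and $R\equiv\Id$.

The quantization of $S$ turns the descendant potential into the ancestor potential, up to a constant~\cite{Giv01,CG}. So the twisted ancestor potential is $R^*\Sh_{z(\one-R\one)}Z^B_\tau$. By~\eqref{eq:rules}, its shift by $bz$ is equivalent to $\Sh_{az}Z^B_\tau$, where $a=\one-R(0)(\one-b)$. Define $\iota$ by substituting these $\tau'$ and $a$, replacing $Q^\beta$ by $Q^\beta e^{\tau\cdot\beta}$, and then specializing $Q^\beta$ to $\kappa_\beta q^{\deg\beta}$.

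Let $f=\sum Q^\beta f_\beta(\tau',a)\neq0$, and let $d$ be the least degree of a class $\beta$ with $f_\beta\ne0$. At $Q=0$, the map $(\sigma,b)\mapsto(\tau,a)$ is an invertible change of variables over $\C[[\lambda^{-1}]]$. In the new variables, the coefficient of $q^d$ in $\iota(f)$ is the finite sum
$$
\sum_{\deg\beta=d}\kappa_\beta\,e^{\tau\cdot\beta}f_\beta(\tau',a).
$$
It is non-zero because the exponentials are linearly independent. So $\iota$ is injective.
\end{proof}

\subsection{The Seidel operator}\label{sec:seidel}

We need the following facts on the equivariant Seidel, or shift, operators~\cite{Sei}, \cite[Section~3]{Iri17}. There are operators $\mathbb S_\pm$ on $H^{\ev}_{\C^*}(W)[z][[q,\tau]]$, semilinear with respect to $\lambda\mapsto\lambda\mp z$. They commute with the quantum connection, and their product is a power of $q$. Moreover
\begin{equation}\label{eq:shift}
M^W_\tau\,\mathbb S_+=\Big(\bigoplus_Bq^{n_B}\,\delta_B(z)\,e^{-z\partial_\lambda}\Big)M^W_\tau .
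\end{equation}
Here $n_B\in\mathbb Z$, and $\delta_B(z)$ is a class on $B$ that is regular at $z=0$. Its value there is $\prod(l\lambda+\rho)^l$, the product over all $l$ and all Chern roots $\rho$ of $N_l$.

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
The theory $Z=\Sh_{az}Z^W_\tau$ is defined over the regular domain $\mathcal R=\C[\lambda][[q,\tau,a]]$. Let $K$ be its fraction field. Embed $\overline K$ into an algebraically closed field $K'$ containing $\Bbbk[[q,\tau,a]]$.

By~\eqref{eq:loc} and~\eqref{eq:rules}, $Z$ is equivalent over $K'$ to $\Sh_{bz}Z^\tw_\sigma$, with $b=\one-P(0)(\one-a)$. The map $(\tau,a)\mapsto(\sigma,b)$ is the identity modulo $q$, so it is an invertible change of variables. Propositions~\ref{prop:factor} and~\ref{prop:untwist} now show that the types of the factors of $Z$ inside the ideal $V_B=P(0)^{-1}H^*(B)$ add up to $\mu(B)$.

Fix a type. Let $m_B$ be its multiplicity in $\mu(B)$, and $d>0$ the dimension of its even part. Let $U\subset V\otimes\overline K$ be the sum of the even parts of all factors of $Z$ of this type. The Galois group of $\overline K/K$ fixes $Z$, so it permutes the factors, and by definition it preserves their types. Hence $U$ is defined over $K$.

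The linear operator $\mathsf S=\mathbb S_+|_{z=0}$ commutes with quantum multiplication, so it preserves $U$. It is invertible over $\mathcal R[q^{-1}]$. Thus $\det(\mathsf S|_U)\in K$ and its inverse are integral over the normal ring $\mathcal R[q^{-1}]$, and therefore
\begin{equation}\label{eq:det}
\det(\mathsf S|_U)=q^mu,\qquad m\in\mathbb Z,\quad u\in\mathcal R^\times .
\end{equation}
The constant term of $u$ is a unit of $\C[\lambda]$, so it does not depend on $\lambda$.

On the other hand, substitute~\eqref{eq:birkhoff} into~\eqref{eq:shift}. The operator $M^\tw_\sigma$ is block-diagonal and equals $\Id$ modulo $(q,\tau)$. Setting $z=0$ in the resulting formula for $P(-z)\mathbb S_+P(-z)^{-1}$, we find that $\mathsf S$ acts on the even part of $V_B$ as $q^{n_B}(\delta_B(0)+O(q,\tau))$. So its eigenvalues there are $q^{n_B}$ times elements that are integral over $\Bbbk[[q,\tau,a]]$ and have residue in $\C^*\lambda^{c_B}$.

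Exactly $dm_B$ of these eigenvalues occur in~\eqref{eq:det}. Hence $m=d\sum m_Bn_B$, and the constant term of $u$ lies in $\C^*\lambda^{d\sum m_Bc_B}$. It follows that $\sum m_Bc_B=0$.
\end{proof}

\begin{proposition}\label{prop:measure}
The function $\mu$ defines a homomorphism of abelian groups $K_0/(\LL-1)\to\mathcal T$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:measure}]
Let $E$ be a vector bundle of rank $r$ on $C$. The scaling action on $\PP(E\oplus\mathcal O)$ has fixed components $C$ and $\PP(E)$, with weight sums $r$ and $-1$. So $\mu(\PP(E))=r\mu(C)$.

Let $C\subset A$ be smooth of codimension $r$. The blow-up of $A\times\PP^1$ along $C\times\{0\}$ has fixed components $\mathrm{Bl}_CA$, $C$ and $A$, with weight sums $1$, $1-r$ and $-1$. Hence
$$
\mu(\mathrm{Bl}_CA)-\mu(\PP(N_{C/A}))=\mu(A)-\mu(C).
$$
By~\cite{Bit}, the group $K_0$ is generated by smooth projective varieties subject to these relations. Finally, $\mu(A\times\PP^1)=2\mu(A)$, so $\mu$ vanishes on the ideal $(\LL-1)$.
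\end{proof}

\section{Calabi--Yau threefolds}\label{sec:CY}

\subsection{The homogeneous Givental group}

In this section $X$ and $Y$ denote arbitrary Calabi--Yau threefolds, that is, smooth projective threefolds with trivial canonical bundle and $b_1=0$. The potentials $F_g$ are series in $Q^\beta=e^{t\cdot\beta}$, where $t\in H^2(X)$. They include the contributions of constant maps.

Fix a graded space $V_h=V^0\oplus V^1\oplus V^2\oplus V^3$ with dimensions $1,h,h,1$, a generator $\one$ of $V^0$, and a symmetric perfect pairing that couples $V^i$ with $V^{3-i}$. Put $\deg z=1$, and define the \emph{weight} of $xz^k$ to be $\deg x+k-1$. Let $\cJ_h$ be the infinite-dimensional affine space of collections of correlators on $V_h$ that satisfy (T1) and vanish unless the total weight of the arguments is zero.

Let $\cG$ be the group of symplectic series on $V_h$ that are homogeneous of degree zero. It acts faithfully on the symplectic space
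$$
\mathbb H=zV^0\oplus V^1\oplus z^{-1}V^2\oplus z^{-2}V^3
$$
as the stabilizer of the flag of partial sums. So it is a connected algebraic group. It acts on $\cJ_h$ by
$$
Z^\gamma=\gamma^*(c\cdot Z),\qquad\text{where }\gamma\one=c\one .
$$
This is the graph sum of~\cite{DSS}, with the leaves $z(\one-\gamma\one)$ resummed by the dilaton equation. The element $-\Id$ acts trivially. Each correlator of $Z^\gamma$ is a finite sum, so the polynomial ring $\C[\cJ_h]$ is a union of finite-dimensional representations of $\cG$.

Grade $H^*(X)$ by half the cohomological degree, and identify $H^{\ev}(X)$ with $V_h$, where $h=b_2(X)$. The ancestor correlators of $X$ at $\tau=0$ form a point $\sA_X\in\cJ_h(\C[[Q]])$.

The coordinates of $\sA_X$ are universal affine-linear combinations of $\chi(X)$ and the derivatives $\partial_t^nF_g$ with $2g-2+n>0$. Indeed, a Gromov--Witten class with an insertion $\one$ is a pull-back, unless $(g,n)$ is $(0,3)$ or $(1,1)$. A class without such an insertion vanishes unless all insertions are divisors, and then it is a multiple of the point class. The same reduction applies to $\sA_X^\gamma$, which again comes from a graded CohFT with flat unit~\cite{PPZ}. Conversely, the derivatives with $n\geq1$ are coordinates of $\sA_X$, and so is $\ba{z\one}_g=(2g-2)F_g$ for $g\geq2$.

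Consider the ideal
$$
\fI_X=\{f\in\C[\cJ_h]\ :\ f(\sA_X^\gamma)=0\text{ for all }\gamma\in\cG(\C)\}.
$$
It is the largest $\cG$-invariant system of algebraic differential equations satisfied by $F_0,F_1,F_2,\dots$

\begin{theorem}\label{thm:CY}
Let $X$ and $Y$ be Calabi--Yau threefolds. Suppose that a non-zero integer multiple of $[X]-[Y]$ lies in $\mathbb Z+(\LL-1)K_0$. Then $b_2(X)=b_2(Y)$ and $\fI_X=\fI_Y$.
\end{theorem}

\subsection{The surviving graphs}

We call a theory over a field \emph{filtered} if the following two conditions hold.
\begin{enumerate}
\item The algebra $V^{\ev}$ is local, and its maximal ideal $\fm$ has codimension one. We have $\fm^4=0$ and $(\fm^i)^\perp=\fm^{4-i}$.
\item Give elements of $\fm^i$ degree $i$ and odd vectors degree $3/2$. Then correlators of positive total weight vanish.
\end{enumerate}
The even correlators of total weight zero descend to the associated graded space. Choose a graded isometry of this space with $V_h$ that takes $e$ to $\one$. We obtain a point of $\cJ_h$, the \emph{graded part} of the theory. Its $\cG$-orbit does not depend on the choice, and does not change under scaling.

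\begin{remark}\label{re:filtered}
Consider $\Sh_TZ^X_\sigma$ with $T\in zH^{\ev}(X)[[z]]$, possibly twisted by~\eqref{eq:twist}. The components of $\sigma$ in $H^{\geq4}$ and the components of $T$ other than $z\one$ have positive weight, and the classes $\operatorname{ch}_k$ have positive degree. The remaining components are resummed by the string, divisor and dilaton equations. By hard Lefschetz, $\fm^i$ is the even cohomology of degree at least $2i$. So this theory is filtered. Its graded part lies in the orbit of $\sA_X$, with $Q^\beta$ replaced by $\kappa_\beta Q^\beta e^{\sigma\cdot\beta}$.
\end{remark}

\begin{proposition}\label{prop:filtered}
The graded parts of two equivalent filtered theories over a field $K$ lie in the same $\cG(K)$-orbit.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:filtered}]
We may assume that $Z'=P^*\Sh_TZ$ with $P=\Id+r_1z+r_2z^2+\cdots$. Then the two theories have the same algebra. We first show that $P$ does not lower degrees on $V^{\ev}[[z]]$.

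The form $b(x,y)=\eta(r_1x,y)$ is symmetric. Listing the trees with four leaves and using (T2), we get
\begin{align*}
\ba{x_1,\dots,x_4}'_0-\ba{x_1,\dots,x_4}_0
={}&\sum_ib\Big(x_i,\prod_{j\ne i}x_j\Big)-\sum_{ij|kl}b(x_ix_j,x_kx_l)\\
&+\eta(x_1x_2x_3x_4,T_2),
\end{align*}
where the second sum has three terms. Both correlators on the left vanish when $\sum\deg x_i\geq5$.

Choose $H\in\fm$ such that $p=H^3$ spans $\fm^3$. The arguments $(p,H,H,H)$ give $b(p,p)=0$. The arguments $(x,H,H,H)$ with $x\in\fm^2$ give
$$
b(x,p)=3b(xH,H^2).
$$
For $x=H^2$ this says that $b(H^2,p)=0$. Since $xH$ is a multiple of $p$, we get $b(\fm^2,p)=0$. So $r_1\fm^3\subset\fm^2$ and $r_1\fm^2\subset\fm$. The symplectic condition gives $2\eta(r_2p,p)=\eta(r_1p,r_1p)=0$, so $r_2\fm^3\subset\fm$. Thus $P$ does not lower degrees. Let $\gamma\in\cG(K)$ be its associated graded.

Now take a graph contributing to an even correlator of $Z'$ of total weight zero. Split the filtration and expand all decorations into homogeneous terms. The ordinary leaves have total weight at least zero. An edge with even ends has weight at least zero, by~\eqref{eq:edge}. An edge with odd ends, or a leaf $T$, has weight at least one. But a vertex of positive weight vanishes. So only the lowest terms of the ordinary leaves and of the even edges survive, and every vertex has weight zero. The surviving sum is the action of $\gamma$ on the graded part of $Z$.
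\end{proof}

\begin{remark}
The element excluded by $b(p,p)=0$ sends the point class to $z\one$. It is exactly the generator of the inversion symmetry found in~\cite{DSS}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
By Remark~\ref{re:filtered}, the generic theories of $X$ and $Y$ are filtered. Their algebras are local, so each of $\mu(X)$ and $\mu(Y)$ is a single type, different from that of a point. Since $\mathcal T$ is free, Proposition~\ref{prop:measure} gives $\mu(X)=\mu(Y)$. In particular, $b_2(X)=b_2(Y)$.

By Proposition~\ref{prop:filtered}, there are $\C$-embeddings $\iota_X,\iota_Y$ of the Novikov rings into a field $K$ such that $\iota_X\sA_X$ and $\iota_Y\sA_Y$ lie in one $\cG(K)$-orbit. The group $\cG(\C)$ is Zariski dense in $\cG(K)$. So each of $\fI_X$ and $\fI_Y$ consists of the complex polynomials that vanish on this orbit.
\end{proof}

\section{The Pfaffian--Grassmannian correspondence}\label{sec:PG}

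We return to R{\o}dland's threefolds $X$ and $Y$. Here $h=1$, and $\cG$ is a Borel subgroup of $\mathrm{Sp}_4$. On both threefolds we identify the hyperplane class $H$ with a fixed generator of $V^1$.

We recall the results in genus zero~\cite{Rod,BCKS,Kim,BCK,Tjo}, in the notation of~\cite{HK}. With $\theta=x\,d/dx$, the Picard--Fuchs operator is
\begin{align*}
\mathcal D={}&9\theta^4-3x(15+102\theta+272\theta^2+340\theta^3+173\theta^4)\\
&-2x^2(1083+4773\theta+7597\theta^2+5032\theta^3+1129\theta^4)\\
&+2x^3(6+675\theta+2353\theta^2+2628\theta^3+843\theta^4)\\
&-x^4(26+174\theta+478\theta^2+608\theta^3+295\theta^4)+x^5(\theta+1)^4 .
\end{align*}
The coefficient of $\theta^4$ is $(x-3)^2(1-57x-289x^2+x^3)$. For $X$ take the solutions
$$
\varpi_0=1+5x+\cdots,\qquad\varpi_1=\varpi_0\log x+O(x)
$$
at $x=0$. For $Y$ take the solutions
$$
\varpi_0=x^{-1}+17x^{-2}+\cdots,\qquad\varpi_1=-\varpi_0\log x+O(x^{-2})
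$$
at $x=\infty$. In both cases put $t=\varpi_1/\varpi_0$ and $Q=e^t$. Then the Yukawa coupling is
\begin{equation}\label{eq:yukawa}
\Upsilon=\partial_t^3F_0=\frac{42-14x}{(1-57x-289x^2+x^3)\,\varpi_0^2\,(\theta t)^3},
\end{equation}
and the solutions of $\mathcal D$ are $\varpi_0$ times those of $\partial_t^2\Upsilon^{-1}\partial_t^2$. The two expansions begin with
\begin{equation}\label{eq:expansions}
\begin{aligned}
\Upsilon_X&=42+196Q+9996Q^2+\cdots,\\
\Upsilon_Y&=14+588Q+97412Q^2+\cdots.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:PG}
\textup{(a)} For every $g\geq1$ there is a rational function $\Phi_g$ in finitely many variables, with complex coefficients, such that the identities
$$
\partial_tF_1=\Phi_1(\Upsilon,\partial_t\Upsilon,\dots),\qquad F_g=\Phi_g(\Upsilon,\partial_t\Upsilon,\dots)\quad(g\geq2)
$$
hold both for $X$ and for $Y$, with non-zero denominators. Thus, by~\eqref{eq:yukawa}, replacing the periods at $x=0$ by the periods at $x=\infty$ turns the potentials of $X$ into those of $Y$.

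\textup{(b)} The coordinates of $\sA_X$ and $\sA_Y$ converge, and they continue meromorphically along every path that avoids the singular points of $\mathcal D$. Continue $\sA_X$ along any such path to a neighbourhood of $\infty$. Then, for $x$ outside a countable set,
$$
\sA_Y(x)=\sA_X(x)^{\gamma(x)},
$$
where $\gamma(x)\in\cG(\C)$ is determined up to sign by the genus zero parts.
\end{theorem}

To deduce this from Theorem~\ref{thm:CY}, we must show that $\fI_X$ expresses all genera through genus zero. We regard $\sA_X$ as a point of $\cJ_1(\C[[x]])$.

\subsection{An auxiliary torus action}

Let $\varepsilon$ be a new variable, and put $k=\C(\lambda)((\varepsilon))$.

\begin{proposition}\label{prop:galois}
Let $\FF$ be an algebraically closed field containing $k((x))$. Every automorphism of $\FF$ over $k(x)$ preserves the $\cG(\FF)$-orbit of $\sA_X$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:galois}]
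Let $f_1,\dots,f_7$ be a general basis of the linear equations of $X$ in $\Gr=\Gr(2,7)$. Let $\PP^2$ have coordinates $y_0,y_1,y_2$ and hyperplane class $\zeta$. Consider the $\PP^1$-bundle over $\Gr\times\PP^2$ with fibre coordinates $u,v$ of classes $\xi-\zeta$ and $\xi-H$. The classes $H,\zeta,\xi$ are globally generated, and their sum is ample. Define $W$ in this bundle by
$$
y_1u=f_1v,\qquad y_2u=f_2v,\qquad f_3=\dots=f_7=0 .
$$
Where $u\neq0$ we can solve for $y_1,y_2$. Where $u=0$ all $f_i$ vanish, and their differentials are independent. So $W$ is smooth, and by adjunction $c_1(W)=H+2\zeta$.

Let $\C^*$ scale $y_0$, so that $\{y_0=0\}$ has class $\zeta+\lambda$. One fixed component is $X=\{y_1=y_2=u=0\}$. On it $\xi=H$ and $\zeta=-\lambda$, and the normal bundle has Chern roots $-\lambda,-\lambda,H+\lambda$. The other fixed points lie in $\{y_0=0\}$ or in $\{v=0\}$. So the class $\xi-\zeta$ has weight $\lambda$ on $X$ and weight zero on the other components.

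Attach Novikov variables $q,q',\varepsilon$ to $H,\zeta,\xi$, and set $q'=0$. Let $\sum q^dJ_d$ be the small $J$-function of $\Gr$, with $J_0=1$. Write
$$
(D)_n=\prod_{i\leq n}(D+iz)\Big/\prod_{i\leq0}(D+iz).
$$
The $I$-function of $W$ is
$$
I=\sum_{d,m\geq0}q^d\varepsilon^mJ_d\,\frac{(H)_d^5\,(\xi)_m^2}{(\xi-H)_{m-d}\,(\xi-\zeta)_m}.
$$
The coefficient of $q^d$ is $O(z^{-d})$ at $z=\infty$. One finds that $(1-\varepsilon)I=\one+\tau/z+O(z^{-2})$, with
$$
\tau\in-\log(1-\varepsilon)\,(H+\zeta)+q\,\C[[\varepsilon]]\,\one .
$$
The mirror theorem for toric bundles~\cite{Bro} and the quantum Lefschetz theorem for convex bundles~\cite{CG,KKP} therefore give
\begin{equation}\label{eq:mirror}
M^W_\tau(z)\one=(1-\varepsilon)I .
\end{equation}

An equivariant integral over a proper space vanishes when the virtual dimension exceeds the degree of the integrand. Since $c_1(W)=H+2\zeta$, each correlator of $Z^W_\tau$ is a polynomial in $q$. Put $x=q\varepsilon/\lambda$. Then $Z^W_\tau$ is defined over $k(x)$.

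We now apply Proposition~\ref{prop:loc} over $k[[x]]$. Write $\sigma|_X=\sigma_0+\sigma_1H+\cdots$, and let us find $\sigma_0$ and $\sigma_1$. We have
$$
I|_X=\sum_{d,n\geq0}(q\varepsilon)^dJ_d\,(H)_d^7\;\frac{\varepsilon^n\,(H+dz)_n^2}{n!\,z^n\,(H+\lambda)_{d+n}} .
$$
Up to terms of positive total degree in $z$ and cohomology classes, this is $\sum x^dJ_d(H)^7_d$, the $I$-function of $X$. Modulo $H^2$ the latter equals $\varpi_0+(\varpi_1-\varpi_0\log x)H/z$.

Also modulo $H^2$, the operator $M^\tw_\sigma$ acts on $H^{\ev}(X)$ as $e^{\sigma/z}$. Indeed, the relevant invariants have an insertion in $H^{\geq4}(X)$. In positive curve degree they vanish by the string equation and the weight count. So~\eqref{eq:birkhoff} and~\eqref{eq:mirror} show that $e^{-\sigma/z}I|_X$ is regular at $z=0$ modulo $H^2$. This forces
$$
\sigma_0=0,\qquad xe^{\sigma_1}=e^{\varpi_1/\varpi_0}.
$$
By Remark~\ref{re:filtered}, the factor of $Z^W_\tau$ on the ideal $V_X=P(0)^{-1}H^*(X)$ is equivalent to a filtered theory whose graded part lies in the orbit of $\sA_X$.

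We claim that $V_X$ is defined over $k(x)$. Put $D=\xi-\zeta+\varepsilon\partial_\varepsilon\tau$, with the derivative taken at fixed $q$. The divisor equation gives
$$
M^W_\tau D=(z\varepsilon\partial_\varepsilon+\xi-\zeta)M^W_\tau\one .
$$
Take the component in $H^0(X)$ and set $z=0$. We see that $P(0)(D-\lambda\one)$ has no such component. Thus $D*$ has the single eigenvalue $\lambda$ on $V_X$. Its other eigenvalues reduce to zero modulo $(q,\varepsilon)$. So $V_X$ is the generalized $\lambda$-eigenspace of $D*$, which proves the claim.

An automorphism over $k(x)$ therefore fixes both $Z^W_\tau$ and $V_X$. By Proposition~\ref{prop:factor}, it takes the factor on $V_X$ to an equivalent theory. We conclude by Proposition~\ref{prop:filtered}.
\end{proof}

\subsection{The action in genus zero}

For $n\geq3$, let $C_n$ be the coordinate $\ba{H,\dots,H}_0$ on $\cJ_1$ with $n$ arguments. So $C_n(\sA_X)=\partial_t^{n-3}\Upsilon_X$.

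The graph of the differential of a genus zero potential is a Lagrangian germ at $-z\one$. An element $\gamma$ acts on it by the linear map $c\gamma^{-1}$~\cite{Giv04}. For a point in the orbit of $\sA_X$ or $\sA_Y$, put $F(u)=\sum C_nu^n/n!$. By the dilaton equation, the intersection of the germ with $\mathbb H$ is the cone over the Legendrian curve
\begin{equation}\label{eq:curve}
u\longmapsto[\,1:u:F'(u):uF'(u)-2F(u)\,],
\end{equation}
up to signs of the coordinates. So $\cG$ acts on such curves by projective transformations. The coordinates of the curve solve $\partial_u^2(F''')^{-1}\partial_u^2$.

\begin{proposition}\label{prop:torelli}
Let $\FF\supset\C((x))$ be a field, and let $\gamma,\gamma'\in\cG(\FF)$. The field generated over $\C$ by the values $C_n(\sA_X^\gamma)$ contains $x$. If $C_n(\sA_X^\gamma)=C_n(\sA_X^{\gamma'})$ for all $n$, then $\gamma'=\pm\gamma$.
\end{proposition}

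\begin{proof}[Proof of Proposition~\ref{prop:torelli}]
We use the classical invariants of a Legendrian curve~\cite{Wil}. In any parameter $u$, its equation can be brought to the form $\partial_u^4+\partial_up\,\partial_u+r$ by rescaling the unknown function. The differentials
$$
\Theta=\Big(r-\frac3{10}p''-\frac9{100}p^2\Big)du^4,\qquad\Pi=\big(p-5\{s,u\}\big)du^2
$$
do not depend on the parameter, and together they determine the equation. Here $ds^4=\Theta\neq0$, and the braces denote the Schwarzian derivative. Put
$$
j=\Pi^2/\Theta,\qquad j_1=(dj)^2/\Pi .
$$
The values of $j$ and $j_1$ at the base point of~\eqref{eq:curve} are $\cG$-invariant rational functions of the $C_n$.

If $\Upsilon$ is proportional to $1+aQ+\cdots$, then $p=2aQ+\cdots$ and $r=aQ/2+\cdots$. So for $a\ne0$,
$$
\Theta=\Big(-\frac{a}{10}Q+\cdots\Big)dt^4,\qquad\Pi=\Big(\frac5{32}+\cdots\Big)dt^2 .
$$
Hence $j$ and $j_1$ are defined at $\sA_X$, and $j$ is not constant. They are rational functions of $x$, since they can be computed from $\mathcal D$.

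We claim that $\C(j,j_1)=\C(x)$. Let $\phi(x)$ be a conjugate of $x$ over $\C(j,j_1)$, expanded as a Puiseux series at $x=0$. It preserves $j$ and $j_1$, hence $\Pi$ and $\Theta$. So it preserves $\mathcal D$ up to a rescaling of the unknown function. Therefore some power of the monodromy at $\phi(0)$ is a single Jordan block. At a point other than $0$ and $\infty$, the leading coefficient of $\mathcal D$ vanishes to order at most two, so there are at least two holomorphic solutions. Thus $\phi(0)$ is $0$ or $\infty$.

The monodromy determines the flag of solutions. The flag determines $t$ up to an affine substitution, and $\Upsilon$ up to a factor. So $\Upsilon_X(Q)$ is proportional to $\Upsilon_X(cQ^\alpha)$ or to $\Upsilon_Y(cQ^\alpha)$, for some $c\ne0$ and $\alpha>0$. By~\eqref{eq:expansions}, $\alpha=1$. The second case is impossible, because
$$
\frac{42\cdot9996}{196^2}\neq\frac{14\cdot97412}{588^2}.
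$$
In the first case $c=1$, so $\phi(x)=x$. This proves the claim and the first assertion.

For the second assertion, consider an element of $\cG(\FF)$ that preserves the curve of $\sA_X$. It induces a reparametrization that fixes the base point and preserves $j$. Since $dj\neq0$ there, the reparametrization is the identity. The curve is irreducible and spans $\PP^3$, so the element is a scalar. A symplectic scalar is $\pm\Id$.
\end{proof}

\subsection{All genera}

\begin{proof}[Proof of Theorem~\ref{thm:PG}]
By~\eqref{eq:martin} and Theorem~\ref{thm:CY}, we have $\fI_X=\fI_Y$. Denote this ideal by $\fI$. Let $\mathcal C=\C[\cJ_1]/\fI$, and let $\mathcal C_0$ be the subring generated by the genus zero correlators. It is $\cG$-stable, and it is generated by the $C_n$.

Let $\FF$ be an algebraic closure of the function field of $\cG$ over $k((x))$, and let $\gamma\in\cG(\FF)$ be the generic point. Evaluation at $\sA=\sA_X^\gamma$ embeds $\mathcal C$ into $\FF$. Let $\mathcal K_0\subset\mathcal K$ be the fraction fields of $\mathcal C_0\subset\mathcal C$. By Proposition~\ref{prop:torelli}, $x\in\mathcal K_0$.

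Take an automorphism of $\FF$ over the compositum $k\mathcal K_0$. By Proposition~\ref{prop:galois}, it moves $\sA$ within its orbit. It fixes the values $C_n(\sA)$, so by Proposition~\ref{prop:torelli} it fixes $\sA$. Hence $\mathcal K\subset k\mathcal K_0$. But $\mathcal K$ lies in the function field of $\cG$ over $\C((x))$, which is linearly disjoint from $k$ over $\C$. Therefore $\mathcal K=\mathcal K_0$.

Let $w$ be any coordinate on $\cJ_1$, and let $U\subset\mathcal C$ be a finite-dimensional $\cG$-stable subspace containing it. There is a non-zero $f\in\mathcal C_0$ with $fU\subset\mathcal C_0$. Every translate of $f$ has the same property. Since $f$ lies in neither $\fI_X$ nor $\fI_Y$, and $\cG$ is irreducible, a general translate vanishes at neither $\sA_X$ nor $\sA_Y$. Replacing $f$ by such a translate, we obtain a relation
\begin{equation}\label{eq:relation}
f(C_3,C_4,\dots)\,w\equiv f_w(C_3,C_4,\dots)\pmod{\fI}
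\end{equation}
with polynomials $f$ and $f_w$. It holds for both threefolds, and $f$ is non-zero for both. Taking $w=\ba{H}_1$ and $w=\ba{z\one}_g$ proves (a).

Convergence and continuation follow from~\eqref{eq:relation} and~\eqref{eq:yukawa}. The continued point $\sA_X(x)$ still satisfies the equations $\fI$. For $x$ outside a countable set, the curves~\eqref{eq:curve} of $\sA_X(x)$ and $\sA_Y(x)$ are given by two bases of solutions of $\mathcal D$ near $x$. So they are related by a projective transformation.

This transformation preserves the osculating flag at the base point, which is the flag defining $\cG$. It also preserves the symplectic form up to a factor. Indeed, both curves are Legendrian, and the tangent lines of each span a hyperplane in $\Lambda^2\mathbb H$. So it is given by an element $\gamma(x)\in\cG(\C)$. As in Proposition~\ref{prop:torelli}, this element is unique up to sign where $dj\neq0$.

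The points $\sA_X(x)^{\gamma(x)}$ and $\sA_Y(x)$ both satisfy $\fI$, and they have the same $C_n$. Outside a countable set, none of the denominators in~\eqref{eq:relation} vanishes at $\sA_Y(x)$. Hence the two points coincide. This proves (b).
\end{proof}

\begin{remark}
Theorem~\ref{thm:PG} is the relation between the two theories on which the computation in~\cite{HK} rests. To obtain numerical tables, Hosono and Konishi also impose a gap condition at the three conifold points and some vanishing conditions in low degree. We do not address these further assumptions, and our argument does not give closed formulas for the functions $\Phi_g$.
\end{remark}

\end{document}
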